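\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{proposition*}{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Shallow trees and small spectral norm]{Shallow parity decision trees for Boolean functions with small spectral norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

In this note we show that a Boolean function with spectral norm $M$ can be evaluated, at all but a small proportion of inputs, by looking at $M^{o(1)}$ parities. We work in the group $G=\F_2^n$, and none of our bounds depends on $n$.

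Some terminology is needed first. For $f:G\to\R$ put
\[
\wh f(r):=\E_{x\in G}f(x)(-1)^{r^tx}\quad\text{and}\quad \|f\|_A:=\sum_r|\wh f(r)|.
\]
The second quantity is the \textit{spectral norm}, and $f$ is \textit{Boolean} if it is $\{0,1\}$-valued. A \textit{parity decision tree} (or just \textit{tree}) examines an input $x$ by querying values $r^tx$, each $r$ chosen in the light of the earlier answers, and then outputs $0$ or $1$. Its \textit{depth} is the largest number of queries made. Its \textit{leaves} are the cosets formed by inputs giving the same answers, and its \textit{error} is the proportion of $x$ at which the output is not $f(x)$.

Kushilevitz and Mansour \cite{KM} showed that Boolean functions of small spectral norm can be learnt efficiently, and that a tree of depth $d$ computes a function of spectral norm at most $2^d$. Converses of two kinds are known for Boolean $f$ with $\|f\|_A\le M$. Green and Sanders \cite{GS} wrote $f$ as a signed sum of $L=O_M(1)$ indicator functions of subspaces, and Sanders \cite{San} obtained $L\le\exp(M^{3+o(1)})$. (See \cite{BGHJN} for a recent and quite different route to singly exponential bounds.) Shpilka, Tal and Volk \cite{STV} found a tree with error $\epsilon$ and depth $O(M^2+\log\epsilon^{-1})$, and Tsang, Wong, Xie and Zhang \cite{TWXZ} showed that $f$ is constant on a coset of codimension $O(M)$.

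All of these results pay a power of $M$ in the depth, the codimension or $\log L$. For the last of them this is unavoidable: Chattopadhyay, Mande and Sherif \cite{CMS} gave an example in which the codimension is $\Omega(M)$, refuting a conjecture of \cite{TWXZ}. Our main result is that the power disappears once a small exceptional set is allowed.

\begin{theorem}\label{thm.main}
Suppose that $f$ is Boolean with $\|f\|_A\le M$, and $\epsilon\in(0,\frac12]$. Then there is a parity decision tree for $f$ with error at most $\epsilon$ and depth at most $M^{o(1)}\log^3\epsilon^{-1}$.
\end{theorem}

Here and below $M\ge2$, logarithms are to base $2$, and $M^{o(1)}$ denotes a function of $M$ alone which is $O_\delta(M^\delta)$ for every $\delta>0$.

In the language of \cite{GS,San} we get the following. The exceptional set is now small compared with the support of $f$, however sparse that is.

\begin{theorem}\label{thm.sum}
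Suppose that $f$ is Boolean with $\|f\|_A\le M$, and $\epsilon\in(0,\frac12]$. Then there are subspaces $V_1,\dots,V_L\le G$ with $L\le\exp(M^{o(1)}\log^5\epsilon^{-1})$ such that
\[
f(x)=\sum_{i=1}^L\pm1_{V_i}(x)\quad\text{for all but at most }\epsilon|\supp f|\text{ points }x\in G.
\]
\end{theorem}

There is also an exact statement, in terms of the degree of $f$ as a polynomial over $\F_2$.

\begin{theorem}\label{thm.exact}
Suppose that $f$ is Boolean with $\|f\|_A\le M$ and has degree $d$ over $\F_2$. Then $f$ is computed without error by a parity decision tree of depth at most $M^{o(1)}d^4$.
\end{theorem}

This should be compared with the bounds $O(Md)$ from \cite{TWXZ} and $O(4^d\log M)$ from the recent work of Zhang \cite{Zha}. In the special case when $\wh f$ has $k\ge2$ non-zero values we have $\|f\|_A\le\sqrt k$ and $d\le\log k$ (see \cite{BC}). The depth is then $k^{o(1)}$, where \cite{TWXZ} gives $O(\sqrt k)$ and the log-rank conjecture for XOR functions predicts a power of $\log k$.

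The example of \cite{CMS} is the indicator function of those tournaments on $m$ vertices which have a sink. Its spectral norm and degree are at most $m$, and it is constant on no coset of codimension $o(m)$. It follows that the powers of $\log\epsilon^{-1}$ in Theorem \ref{thm.main} and of $d$ in Theorem \ref{thm.exact} cannot be taken below $1$. A sum of $M$ independent characters shows that Theorem \ref{thm.main} does not extend to integer-valued functions.

Two things are not achieved here. We have not removed the exceptional set from Theorem \ref{thm.sum}, and the proof uses compactness and gives no rate for the $o(1)$.

\section{Plan and conditional proofs of the theorems}

On the Fourier side we use counting measure, so that $\|F\|_p^p=\sum_r|F(r)|^p$ and $F*F'(w)=\sum_{r+s=w}F(r)F'(s)$. We regard the restriction of $f$ to a coset $x+W^\perp$ as a function on a smaller group of the same kind. Up to sign its Fourier coefficients are
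\begin{equation}\label{eq.res}
\sum_{r\in C}\wh f(r)(-1)^{r^tx}\quad\text{for }C\in G/W,
\end{equation}
so restriction does not increase the spectral norm. To \textit{query} $W$ is to query a basis of it.

If $f$ is Boolean then $\wh f*\wh f=\wh f$, so when $\wh f$ is large there is a great deal of cancellation in this convolution. Our main task is to show that such cancellation is always caused by a subspace of low dimension. Call a probability measure $\nu$ on $G$ \textit{$T$-spread} if
\begin{equation}\label{eq.spread}
\sum_{C\in G/W}\max_{r\in C}\nu(r)\ge1-T^{-1}
\end{equation}
for every $W\le G$ with $\dim W\le T^2$.

\begin{proposition}\label{prop.nc}
Suppose that $D\ge1$ and $\eta>0$; $T$ is sufficiently large in terms of $D$ and $\eta$; and $p\ge1$ has $(1-1/p)D\le1/80$. Suppose that $F:G\to\R$ is non-zero, and that $\nu:=|F|^p/\|F\|_p^p$ is $T$-spread and at least $T^{-D}$ on its support. Then $\|F*F\|_p\ge T^{-\eta}\|F\|_p^2$.
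\end{proposition}

The proof occupies \S\ref{sec.add} and \S\ref{sec.nc}. It leads to trees whose error is a negative power of $M$. For smaller errors we use two facts about cosets, both established in \S\ref{sec.dense}.

\begin{proposition}\label{prop.cover}
Suppose that $S\subset G$ is non-empty with $\|1_S\|_A\le M$, and $\epsilon\in(0,\frac12]$. Then for some $K\le(M/\epsilon)^{O(1)}$ there are at most $K$ cosets, each of size between $|S|/K$ and $|S|$, which cover all but at most $\epsilon|S|$ points of $S$.
\end{proposition}

Call cosets $x_i+W_i^\perp$ \textit{independent} if the sum of the spaces $W_i$ is direct.

\begin{proposition}\label{prop.ind}
Suppose that $f$ is Boolean with $\|f\|_A\le M$ and $\E f\le\frac14$; and $U_1,\dots,U_m$ are independent cosets with $\E_{U_i}f\ge\frac12$ for each $i$. Then $m=O(\log^2M)$.
\end{proposition}

Assuming these three results, we begin by iterating the first.

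\begin{lemma}\label{lem.poly}
Suppose that $\delta,B>0$, and $f$ is Boolean with $\|f\|_A\le M$. Then there is a tree for $f$ with depth $O_{\delta,B}(M^\delta)$ and error at most $M^{-B}$.
\end{lemma}

\begin{proof}
Constants may depend on $\delta$ and $B$, and we may assume that $M$ is large. Put $T:=M^\delta$. Since $\delta$ is arbitrary it is enough to achieve depth $O(T^7)$. Let $\eta:=2^{-12}$ and $p_i:=(1-2^{-i})^{-1}$. Fix $i_0\ge7$ with $(B+2)(p_{i_0}-1)\le\delta$, and let $i_1:=i_0+2\lceil1/(\delta\eta)\rceil$. For a restriction $h$ of $f$ put
\[
N_i=N_i(h):=\|\wh h\|_{p_i}\quad\text{and}\quad\Phi(h):=\sum_{i=i_0}^{i_1}\ln(1+N_i^{p_i}).
\]
Then $N_i\le N_{i+1}\le M$ and $0\le\Phi(h)=O(\log M)$. We claim that if $N_{i_0}\ge T$ then there is some $W$ with $\dim W\le T^2$ and
\begin{equation}\label{eq.drop}
\E_x\Phi(h|_{x+W^\perp})\le\Phi(h)-\frac1{24T}.
\end{equation}

By the pigeonhole principle some $i\in[i_0,i_1]$ has $N_{i+2}\le T^\eta N_i$. Put $p:=p_i$ and $\tau:=T^{-2^{i-8}}$. Write $\wh h=F+E$, where $F$ consists of the values of modulus at least $\tau N_{i+2}$. Since $1-p_{i+2}/p_{i+1}\ge2^{-i-2}$, interpolating between $\ell_{p_{i+2}}$ and $\ell_\infty$ gives
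\[
\|E\|_p\le\|E\|_{p_{i+1}}\le\tau^{2^{-i-2}}N_{i+2}=T^{-4\eta}N_{i+2}\le T^{-3\eta}N_i.
\]
In particular $\|F\|_p\ge N_i/2$. Now $F*F=\wh h-E*(\wh h+F)$ and $1+1/p=2/p_{i+1}$, so by Young's inequality
\[
\|F*F\|_p\le N_i+2\|E\|_{p_{i+1}}N_{i+1}\le3T^{-2\eta}N_i^2<T^{-\eta}\|F\|_p^2.
\]
The measure $|F|^p/\|F\|_p^p$ is at least $\tau^2$ on its support, so Proposition \ref{prop.nc} with $D=2^{i-7}$ shows that it is not $T$-spread. Let $W$ witness this. Write $s_C$ and $m_C$ for the sum and the maximum of $|\wh h|^p$ over a coset $C$ of $W$. The sum of some non-negative numbers less their maximum is monotone in each of them, and hence
\[
\sum_C(s_C-m_C)\ge\frac{\|F\|_p^p}{T}\ge\frac{N_i^p}{4T}.
\]
By \eqref{eq.res}, orthogonality and Jensen's inequality,
\[
\E_xN_i(h|_{x+W^\perp})^p\le\sum_C\Big(\sum_{r\in C}\wh h(r)^2\Big)^{p/2}\le\sum_Cm_C^{1-p/2}s_C^{p/2}\le N_i^p-\frac13\sum_C(s_C-m_C).
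\]
The same calculation shows that no other $N_j^{p_j}$ increases on average. Concavity of the logarithm now gives \eqref{eq.drop}.

We build the tree in rounds. As long as the current restriction has $N_{i_0}\ge T$, query the space $W$ above. By \eqref{eq.drop} the expected number of rounds, from any starting coset, is $O(T\log M)$. Applying Markov's inequality repeatedly, after $O(T\log^2M)$ rounds the process has stopped for all but a proportion $M^{-B-1}$ of inputs.

Suppose it has stopped at $h$, so that $N_{i_0}(h)<T$. Let $g$ be the part of the Fourier series of $h$ with coefficients of modulus at least $M^{-B-2}$. Then
\[
\|g\|_A\le T^{p_{i_0}}M^{(B+2)(p_{i_0}-1)}\le T^3\quad\text{and}\quad\E(h-g)^2\le M^{-B-1}.
\]
We finish by sampling, as in \cite{Gro,CLS}. Let $g'$ be an average of $O(T^6\log M)$ independent copies of $\|g\|_A\sgn\wh g(r)(-1)^{r^tx}$, where $r$ is drawn with probability proportional to $|\wh g(r)|$. (If $g=0$ take $g'=0$.) By Hoeffding's inequality some choice has $|g-g'|\le\frac18$ off a set of density $M^{-B-1}$. Also $|h-g|\le\frac14$ off a set of density $16M^{-B-1}$. Query the sampled parities and round $g'$. The total error is at most $18M^{-B-1}\le M^{-B}$.
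\end{proof}

The next step adapts the algorithm of Beals, Buhrman, Cleve, Mosca and de Wolf \cite{BBCMW} which builds a decision tree out of certificates.

\begin{lemma}\label{lem.half}
Suppose that $f$ is Boolean with $\|f\|_A\le M$ and $\alpha:=\E f\in(0,\frac12]$. Then there is a tree for $f$ with depth at most $M^{o(1)}\log^2\alpha^{-1}$ and error at most $\alpha/2$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop.cover} to $S:=\supp f$ with $\epsilon=\frac1{16}$. On each of the resulting cosets take a tree with error at most $1/(16K)$ from Lemma \ref{lem.poly}. The family $\mathcal U$ of all leaves with output $1$ satisfies
\[
\Big|S\setminus\bigcup\mathcal U\Big|\le\frac{|S|}8\quad\text{and}\quad\sum_{U\in\mathcal U}|U\setminus S|\le\frac{|S|}{16},
\]
and its members have codimension at most $c:=\log\alpha^{-1}+M^{o(1)}$.

We again proceed in rounds, starting from $G$. At a coset $H$, call $U\in\mathcal U$ \textit{active} if it meets $H$ and $\E_{U\cap H'}f\ge\frac12$ both for $H'=H$ and for the cosets $H'$ of all earlier rounds. Stop if $\E_Hf>\frac14$ or nothing is active. Otherwise the sets $U\cap H$ with $U$ active are proper cosets in $H$. Choose a maximal independent family of them and query the sum of their annihilators. By Proposition \ref{prop.ind} for $f|_H$ this takes $O(c\log^2M)$ queries. By maximality the annihilator of every active $U\cap H$ meets the queried space non-trivially. So if $U$ is still active in the next round then its relative codimension has fallen, and there are at most $c$ rounds.

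Fix $U$. The cosets $H$ at which $U$ first fails the density condition are disjoint, and each has $|U\cap H\cap S|\le|(U\cap H)\setminus S|$. Hence $U$ is active at the final coset of all but at most $|U\setminus S|$ points of $U\cap S$. It follows that all but at most $3|S|/16$ points of $S$ finish in cosets with $\E_Hf>\frac14$. These cosets have total measure at most $4\alpha$. On each of them attach a tree with error at most $\frac1{16}$ from Lemma \ref{lem.poly}, and output $0$ elsewhere. The error is at most $3\alpha/16+\alpha/4\le\alpha/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Start with the trivial tree, and always label leaves by majority. At every leaf on which the minority value has density at least $\epsilon/2$, apply Lemma \ref{lem.half} to the restriction of $f$ or of $1-f$. Repeat this $\lceil\log\epsilon^{-1}\rceil$ times. The error contributed by the leaves still being refined at least halves each time, so it ends at most $\epsilon/2$. The other leaves contribute at most $\epsilon/2$.
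\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sum}]
We may assume that $S:=\supp f$ is non-empty. Apply Proposition \ref{prop.cover} with $\epsilon/3$. On the $i$th coset take a tree from Theorem \ref{thm.main} with error at most $\epsilon/(3K)$, and let $g_i$ be its output, extended by zero. Each $g_i$ is a sum of at most $\exp(M^{o(1)}\log^3\epsilon^{-1})$ indicator functions of cosets. The function $g:=\max_ig_i$ differs from $f$ at no more than $2\epsilon|S|/3$ points, and $|\supp g|\le K|S|$.

We replace the maximum by the probabilistic polynomial of \cite{ABFR}. For each $0\le j\le\lceil\log K\rceil$ take $O(\log(K/\epsilon))$ independent random sets $I$ of indices, each index being included independently with probability $2^{-j}$. Put
\[
P:=1-\prod_I\Big(1-\sum_{i\in I}g_i\Big).
\]
Then $P=0$ wherever $g=0$. If exactly $k\ge1$ of the $g_i(x)$ are $1$ and $k\le2^j<2k$, then a set of density $2^{-j}$ contains exactly one of these indices with probability at least $\frac16$. Hence $P(x)=1$ with probability at least $1-\epsilon/(3K)$, and some $P$ differs from $g$ at no more than $\epsilon|S|/3$ points. It remains to expand the product, which has $O(\log^2(K/\epsilon))$ factors, and to note that every coset is a subspace or a difference of two subspaces.
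\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.exact}]
We use the degree reduction of \cite{TWXZ}. Suppose that $d\ge1$. A non-constant polynomial of degree at most $d$ takes each value with density at least $2^{-d}$. So Theorem \ref{thm.main} with $\epsilon=2^{-d-1}$ gives a leaf $x+W^\perp$ on which $f$ is constant, with $\dim W\le M^{o(1)}d^3$. For each $y$ the polynomial $f(\cdot+y)+f$ has degree less than $d$, and hence $f$ has degree less than $d$ on every coset of $W^\perp$. Query $W$ and apply induction.
\end{proof}

\section{From equal sums to additivity}\label{sec.add}

A useful example to keep in mind is a measure on sums of $j$ vectors from a large basis. For a typical pair $(x,y)$, the solutions of $x'+y'=x+y$ in the support come from exchanging basis vectors, so that $x'$ is a part of $x$ plus a part of $y$. We show here that something similar holds for every measure with support of polynomial size, modulo a subspace of low dimension. We write $\mathrm H$ for entropy and $\mathrm I$ for mutual information, and $o(1)$ refers to $T\to\infty$.

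\begin{lemma}\label{lem.span}
Suppose that $D\ge1$ and $T$ is large. Suppose that $\lambda$ is a probability measure on $G$ with $|\supp\lambda|\le T^D$ and $\lambda(0)\ge\frac15$; $R_1,R_2,\dots$ are independent with law $\lambda$; and $S_t:=R_1+\dots+R_t$. Then there is some $t\in[T^{1/4},T^{1/2}]$ and there are subspaces $V(y)\le G$, for $y\in G$, such that
\[
\E\dim V(S_t)=O_D(t)\quad\text{and}\quad\Prob(R_1\notin V(S_t))\le\tfrac1{20}.
\]
\end{lemma}

\begin{proof}
The quantity $a(s):=\mathrm H(R_1|S_s)$ is non-decreasing by the data processing inequality, and $b(s):=\mathrm H(S_s)/s$ has $b(2s)\le b(s)$. Both lie in $[0,D\log T]$. There are at least $\frac15\log T$ powers of two in $[T^{1/4},\frac12T^{1/2}]$, so one of them, $s$, has
\[
a(2s)-a(s)\le10D\quad\text{and}\quad b(s)-b(2s)\le10D.
\]
Put $S:=S_{2s}$, $Z:=S_s$ and $R:=R_1+R_{2s}$. Then
\[
\mathrm H(Z|S)=2\mathrm H(S_s)-\mathrm H(S_{2s})\le20Ds,
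\]
and, since the two halves of the sum are independent,
\[
\mathrm I(R;Z|S)\le\mathrm H(R_1,R_{2s}|S)-\mathrm H(R_1,R_{2s}|Z,S)\le2a(2s)-2a(s)\le20D.
\]
Let $\pi_y$ be the law of $Z$ given $S=y$, and $J:=2000D$. Define $V(y)$ to be the span of those $v$ with
\[
\beta_y(v):=\sum_z\sqrt{\pi_y(z)\pi_y(z+v)}\ge2^{-J}.
\]

To bound the dimension, let $Z'$ have law $\pi_y$. The binary entropy of $q$ is at least $4q(1-q)$, so by the Cauchy--Schwarz inequality $\mathrm H(Z'|Z'+\langle v\rangle)\ge\beta_y(v)^2$ for $v\ne0$. If $v_1,\dots,v_k$ are linearly independent then the chain rule, applied to the coordinates of $Z'$ in a basis containing them, gives $\mathrm H(Z')\ge\sum_i\mathrm H(Z'|Z'+\langle v_i\rangle)$. Thus $\dim V(y)\le4^J\mathrm H(Z')$, and $\E\dim V(S)=O_D(s)$.

Exchanging $R_1$ and $R_{2s}$ fixes $S$ and $R$ and takes $Z$ to $Z+R$. So the law $\pi'$ of $Z$ given $(S,R)=(y,v)$ is invariant under translation by $v$. By Jensen's inequality
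\[
\beta_y(v)\ge\E_{z\sim\pi'}\sqrt{\frac{\pi_y(z)\pi_y(z+v)}{\pi'(z)\pi'(z+v)}}\ge2^{-\mathrm{KL}(\pi'\|\pi_y)}.
\]
The relative entropy in the exponent has mean $\mathrm I(R;Z|S)$, and so $\Prob(R\notin V(S))\le20D/J=\frac1{100}$. Finally condition on the event $R_{2s}=0$, which has probability at least $\frac15$, and take $t:=2s-1$.
\end{proof}

\begin{lemma}\label{lem.add}
For every $D\ge1$ there is some $\kappa=\kappa(D)>0$ such that the following holds for all sufficiently large $T$. Suppose that $\lambda_0$ is a probability measure on $G$ with $|\supp\lambda_0|\le T^D$; $X,Y,X',Y'$ are random variables with $X+Y=X'+Y'$; and the laws of $(X,Y)$ and $(X',Y')$ are both at most $T^{1/10}\lambda_0\otimes\lambda_0$. Then there is some $W\le G$ with $\dim W\le T$, and there are maps $\alpha,\beta:G\to G$, such that
\[
\Prob(X'\in\alpha(X)+\beta(Y)+W)\ge\kappa.
\]
\end{lemma}

\begin{proof}
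Let $\lambda$ be the average of $\lambda_0$, the point mass at $0$, and the laws of $X$, $Y$ and $X'$. Both pairs have density at most $Q:=25T^{1/10}$ with respect to $\lambda\otimes\lambda$. Write $k$ for the density of $(X,Y)$. The $\lambda$-average of $k$ in either variable is at most $5$. Apply Lemma \ref{lem.span} (with $D+1$) to get $t$ and $V$, say with $\E\dim V(S_t)\le Ct$. Note that $Q=o(t)$.

Given $R_1,\dots,R_t$, run independent Poisson processes in which, for each ordered pair $i\ne j$ and each $x'\in G$, the point $x'$ arrives with label $(i,j)$ at rate
\[
\frac1{t-1}\,k(R_i,R_j)\,\Prob(X'=x'\mid X=R_i,\,Y=R_j).
\]
Let $U_\tau$ be the span of the points of $V(S_t)$ which have arrived by time $\tau$.

We also use a second probability $\Prob^*$. Under it $(R_1,R_2)=(X,Y)$, the variables $R_3,\dots,R_t$ are independent with law $\lambda$ and independent of $(X,Y,X',Y')$, and the processes are generated from $R_1,\dots,R_t$ as before. The dimension of $U_\tau$ rises by one whenever a point of $V(S_t)\setminus U_\tau$ arrives. By symmetry in the labels, with $L:=20C$,
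\[
Ct\ge\E\dim U_L=t\int_0^L\Prob^*(X'\in V(S_t)\setminus U_\tau)\,d\tau.
\]
Since $U_\tau$ increases with $\tau$, it follows that $\Prob^*(X'\in V(S_t)\setminus U_L)\le\frac1{20}$.

Next put $q(x,y):=\Prob(x\notin V(x+y+R_3+\dots+R_t))$ and $q(x):=\E_{y\sim\lambda}q(x,y)$. For fixed $x$, the indicator of the event $x\notin V(x+R_2+\dots+R_t)$ is a symmetric function of $t-1$ independent variables. Its centred conditional expectations given the individual variables are orthogonal, so $\E_{y\sim\lambda}(q(x,y)-q(x))^2\le1/(t-1)$. Using $X+Y=X'+Y'$ we get
\[
\Prob^*(X'\notin V(S_t))=\E q(X',Y')\le5\E_{x\sim\lambda}q(x)+\sqrt{\frac Q{t-1}}\le\frac5{20}+o(1).
\]

Sort the points arriving by time $L$ into four classes, according as their label involves neither $1$ nor $2$, only $1$, only $2$, or both. Under $\Prob^*$ the expected sizes of the classes are at most $Lt$, $10L$, $10L$ and $2LQ/(t-1)$ respectively. So with probability at least $1-\frac8{20}-o(1)\ge\frac12$ the classes have sizes at most $T$, $200L$, $200L$ and $0$, and $X'$ is in the span of their union.

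Let $W$ be the span of the first class, or $\{0\}$ if that class has more than $T$ points. Choose elements $\alpha$ and $\beta$ uniformly from the spans of the second and third classes. Then $X'\in\alpha+\beta+W$ with probability at least $\kappa:=2^{-400L-1}$. Given $R_3,\dots,R_t$, the first class is independent of $(X,Y,X')$, the rates for the second depend only on $X$, and those for the third only on $Y$. We may therefore generate $W$, together with $\alpha(x)$ and $\beta(y)$ for all possible values $x$ and $y$, independently of $(X,Y,X')$. Some outcome of this has the required property.
\end{proof}

Given a probability measure $\nu$ and $w\in G$, list the pairs $(r,s)$ with $r+s=w$ in decreasing order of $\nu(r)\nu(s)$, breaking ties lexicographically. We call the position of a pair in this list its \textit{rank}, and write $\pi_k(w)$ for the value of $\nu(r)\nu(s)$ at rank $k$.

\begin{corollary}\label{cor.few}
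For every $D\ge1$ there is an integer $K=K(D)$ such that the following holds for all sufficiently large $T$. Suppose that $|\supp\nu|\le T^D$, and \eqref{eq.spread} holds whenever $\dim W\le T$. Then $\sum_w\sum_{k>K}\pi_k(w)\le T^{-1/10}$.
\end{corollary}

\begin{proof}
Take $K:=\lceil2/\kappa(D)\rceil$ and suppose that the sum is $\theta>T^{-1/10}$. Choose $(w,k)$ with $k>K$ with probability $\pi_k(w)/\theta$, and choose $j\in\{1,\dots,K\}$ uniformly. Let $(X,Y)$ and $(X',Y')$ be the pairs with sum $w$ and ranks $k$ and $k-j$. Since $\pi_k(w)$ decreases with $k$, both have law at most $\theta^{-1}\nu\otimes\nu$. Lemma \ref{lem.add} gives $W$, $\alpha$ and $\beta$.

Mark one element of greatest mass in each coset of $W$. By \eqref{eq.spread}, $X'$ is unmarked with probability at most $1/(\theta T)$. Given $(X,Y)$, the variable $X'$ is uniform on $K$ distinct elements, and at most one of them is the marked element of $\alpha(X)+\beta(Y)+W$. Hence $\kappa\le1/K+1/(\theta T)$, which is false for large $T$.
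\end{proof}

\section{A variant of Pouzet's theorem}\label{sec.nc}

We now turn to the main proposition.

\begin{proposition*}[Proposition \ref{prop.nc}]
Suppose that $D\ge1$ and $\eta>0$; $T$ is sufficiently large in terms of $D$ and $\eta$; and $p\ge1$ has $(1-1/p)D\le1/80$. Suppose that $F:G\to\R$ is non-zero, and that $\nu:=|F|^p/\|F\|_p^p$ is $T$-spread and at least $T^{-D}$ on its support. Then $\|F*F\|_p\ge T^{-\eta}\|F\|_p^2$.
\end{proposition*}

For the example at the start of \S\ref{sec.add} this is close to a theorem of Pouzet \cite{Pou}. He showed that if two non-zero homogeneous elements of $\R[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2)$ have product zero, then all their monomials meet a set of variables whose size is bounded in terms of the degrees. We borrow from his proof the combination of Ramsey's theorem with a lexicographically greatest word. The extra difficulty is that we are given no variables, and Lemma \ref{lem.add} is used to find substitutes for them. The use of generic points in an ultraproduct follows Hrushovski \cite{Hru}.

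Suppose that the proposition fails for some $D$ and $\eta$. Take a sequence of counterexamples with $T\to\infty$ and $\|F\|_p=1$, and pass to a non-principal ultrapower of a set-theoretic universe containing them. We obtain internal objects $T,p,G,F,\nu$ satisfying the hypotheses, with $T$ infinite and $\|F*F\|_p<T^{-\eta}$. The results of \S\ref{sec.add} apply to internal objects by transfer. Lengths of tuples below are standard.

An object is \textit{definable} if it is the unique solution of a first-order formula with parameters $T,p,F$. There are countably many definable objects. Whenever we select an element or a subspace we take the lexicographically first available, so that such selections preserve definability. We make three further definitions.
\begin{itemize}
\item A non-negative number is \textit{negligible} if it is at most $T^{-\gamma}$ for some standard rational $\gamma>0$.
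\item A tuple in $G^a$ is \textit{generic} if it lies in no definable set of negligible $\nu^{\otimes a}$-measure. Subtuples and permutations of generic tuples are generic.
\item A subspace is \textit{small} if it is definable and its dimension is at most a standard multiple of $T^{3/2}$. The union $\mathcal W$ of the small subspaces is a subgroup of $G$, and $x\equiv y$ means $x+y\in\mathcal W$.
\end{itemize}

\begin{lemma}\label{lem.gen}
Suppose that $\phi$ and $\phi'$ are definable maps between powers of $G$.
\begin{enumerate}
\item If $\phi:G^a\to G^b$, $x$ is generic and $\lambda$ is the image of $\nu^{\otimes a}$ under $\phi$, then $\phi(x)$ is generic if and only if $\lambda(\phi(x))\le T^\gamma\nu^{\otimes b}(\phi(x))$ for all standard rational $\gamma>0$.
\item If $(x,x')$, $\phi(x)$ and $\phi'(x')$ are generic then so is $(\phi(x),\phi'(x'))$.
\item If $u,v\in G$ are each generic and $u\equiv v$ then $u=v$.
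\item If $(x,x')$ is generic and $\phi(x)\equiv\phi'(x')$ in $G$ then $\phi(x)\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set where $\lambda>T^\gamma\nu^{\otimes b}$ has $\nu^{\otimes b}$-measure at most $T^{-\gamma}$, which gives one direction. For the other, if $B$ is definable with $\nu^{\otimes b}(B)\le T^{-2\gamma}$ then $B\cap\{\lambda\le T^\gamma\nu^{\otimes b}\}$ has $\lambda$-measure at most $T^{-\gamma}$, and so does not contain $\phi(x)$.

(2) This follows from (1), since the image measure is a product.

(3) If $W$ is small then by \eqref{eq.spread} every generic element is the first element of greatest mass in its coset of $W$.

(4) Say the congruence holds modulo the small space $W$. Call a coset of $W$ popular if its preimage under $\phi$ has measure at least $1/T$. The pairs $(y,y')$ for which $\phi(y)$ and $\phi'(y')$ lie in the same unpopular coset have measure at most $1/T$. So $\phi(x)$ lies in a popular coset. There are at most $T$ of these, and together they span a small space.
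\end{proof}

In this setting Lemma \ref{lem.add} takes the following form.

\begin{lemma}\label{lem.grid}
There is a standard $N$ with the following property. Suppose that for $1\le a,b\le N$ the triples $(x_a,y_b,\bar y_b)$ and $(x'_{ab},y'_{ab},\bar y'_{ab})$ are generic, are values of definable maps at one generic tuple $z$, and satisfy
\[
x_a+y_b+\bar y_b\equiv x'_{ab}+y'_{ab}+\bar y'_{ab}.
\]
Then $x'_{ab}+x'_{a'b}+x'_{ab'}+x'_{a'b'}\equiv0$ for some $a<a'$ and $b<b'$.
\end{lemma}

\begin{proof}
Let $\kappa:=\kappa(3D)$. By the K\H{o}v\'ari--S\'os--Tur\'an theorem we may choose $N$ so that every subset of $\{1,\dots,N\}^2$ of density at least $\kappa/2$ contains the corners of a rectangle. Let $W_0$ be a small space modulo which all the congruences hold.

Regard the triples as functions of $z\in G^m$. Let $Z_0$ be the definable set of points at which the congruences hold modulo $W_0$ and the inequality of Lemma \ref{lem.gen}(1) holds, with $\gamma=1/40$, for each of the triples. It contains the given tuple. For $W\ge W_0$ let $Z(W)$ be the part of $Z_0$ on which none of the four-term sums in the conclusion lies in $W$.

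Suppose that $Z(W)$ has measure at least $T^{-1/40}$. Sample a point from $\nu^{\otimes m}$ conditioned on $Z(W)$, and sample $(a,b)$ uniformly. Both triples then have law at most $T^{1/20}\nu^{\otimes3}$. So Lemma \ref{lem.add} applies in $G/W_0$, with $\lambda_0$ the image of $\frac12(\nu+\nu*\nu)$ and
\[
(X,Y,X',Y')=(x_a,\;y_b+\bar y_b,\;x'_{ab},\;y'_{ab}+\bar y'_{ab}).
\]
It gives $W'\ge W_0$ with $\dim W'/W_0\le T$, and maps $\alpha,\beta$. On a proportion at least $\kappa/2$ of $Z(W)$, by measure, we have $x'_{ab}\in\alpha(x_a)+\beta(y_b+\bar y_b)+W'$ for at least $\kappa N^2/2$ pairs $(a,b)$. These pairs contain a rectangle, and the corresponding four-term sum lies in $W'$. Hence the measure of $Z(W+W')$ is at most $1-\kappa/2$ times that of $Z(W)$.

After $O(\log T)$ such steps we reach a space $W$ with $\dim W/W_0\le T^{3/2}$ for which $Z(W)$ has measure less than $T^{-1/40}$. The first space with these two properties is small, and the given generic tuple is not in its $Z(W)$.
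\end{proof}

Now choose a sequence $(z_q)_{q\in\Q}$ in $G$ whose finite increasing subtuples are all generic and which is \textit{indiscernible}: each definable subset of $G^m$ contains all or none of the tuples $(z_{q_1},\dots,z_{q_m})$ with $q_1<\dots<q_m$. To meet finitely many of these requirements, take a long finite sequence of independent samples from $\nu$, which avoids any finitely many negligible events with positive probability, and apply Ramsey's theorem. They can then all be met by countable saturation of the ultrapower.

For a definable $g:G^m\to G$ and an increasing tuple $q\in\Q^m$ write $g(q):=g(z_{q_1},\dots,z_{q_m})$. By indiscernibility, whether such elements are generic, whether a sum of them lies in $\mathcal W$, and the sign of $F$ at them, all depend only on the relative order of the indices.

Call $g$ a \textit{term} if $g(q)$ is generic and there are functions $e_1,\dots,e_m:\Q\to G/\mathcal W$ with
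\[
g(q)+\mathcal W=e_1(q_1)+\dots+e_m(q_m)\quad\text{for all increasing }q.
\]
The $e_i$ are unique up to additive constants, and by indiscernibility each is either constant or injective. We call the non-constant ones, taken up to additive constants, the \textit{letters} of $g$. Read in order they form the \textit{word} of $g$, which may be empty. The identity map on $G$ is a term. From here on $K:=K(D)$ is the constant of Corollary \ref{cor.few}.

\begin{lemma}\label{lem.word}
Every word has length at most $\log K$. The sign of $F(g(q))$ is non-zero and depends only on the word of the term $g$.
\end{lemma}

\begin{proof}
Suppose that $g$ has $j$ letters, and take $q_1<q_1'<\dots<q_m<q_m'$. For each set $I$ of positions of letters, let $u_I$ be the value of $g$ with primed indices exactly on $I$, and $v_I$ the value with primed indices exactly off $I$. The pairs $(u_I,v_I)$ are generic by Lemma \ref{lem.gen}(2), and their sums are all congruent modulo some small $W_0$.

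The $u_I$ are pairwise incongruent. Indeed, if $u_I\equiv u_{I'}$ and $i\in I\setminus I'$, then the congruence survives a slight change in $q_i'$, although this changes the class of $u_I$ and not that of $u_{I'}$. So we have $2^j$ distinct pairs in $G/W_0$ with the same sum. Corollary \ref{cor.few} applies to the image of $\nu$ in $G/W_0$, and shows that the image of a generic pair has rank at most $K$. Thus $2^j\le K$.

For the second part, generic elements lie in $\supp\nu=\supp F$. Let $g$ and $g'$ have the same word, and choose $q$ and $q'$ so that corresponding letters receive the same index. The class of $g(q)+g'(q')$ is the same for all such choices. Comparing two choices with disjoint sets of indices, Lemma \ref{lem.gen}(4) shows that this class is zero. Then $g(q)=g'(q')$ by Lemma \ref{lem.gen}(3), and the result follows by indiscernibility.
\end{proof}

\begin{lemma}\label{lem.closed}
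Suppose that $g:G^m\to G$ is a term; $P,Q$ is a partition of $\{1,\dots,2m\}$ into two sets of size $m$; and $g',g'':G^{2m}\to G$ are definable. Suppose that for increasing $q$ the pair $(g'(q),g''(q))$ is generic and $g'(q)+g''(q)=g(q_P)+g(q_Q)$. Then $g'$ and $g''$ are terms.
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $g'$. Fix a position $i$, say in $P$. For $1\le l\le2m$ choose rationals $q_{l,1}<\dots<q_{l,N}<\tilde q_l$ in $(l,l+1)$. Let $q^{ab}$ have $i$th entry $q_{i,a}$ and $l$th entry $q_{l,b}$ for $l\ne i$.

Let $x_a$ be the value of $g$ at the tuple indexed by $P$ which has $q_{i,a}$ in position $i$ and $\tilde q_l$ in every other position $l$. Let $y_b$ be its value with $\tilde q_i$ in position $i$ and $q_{l,b}$ in every other position $l\in P$. Put
\[
\bar y_b:=g((q_{l,b})_{l\in Q}),\quad x'_{ab}:=g'(q^{ab}),\quad y'_{ab}:=g''(q^{ab}),\quad\bar y'_{ab}:=g(\tilde q_P).
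\]
Both triples are generic by Lemma \ref{lem.gen}(2). Since $g$ is a term we have $x_a+y_b\equiv g(q_P^{ab})+g(\tilde q_P)$, so their sums are congruent.

Lemma \ref{lem.grid} and indiscernibility now tell us the following. The change in the class of $g'(q)$ caused by moving $q_i$ from $\rho$ to $\rho'$ is unaltered if all the other coordinates are increased, provided that the intervals swept out by the different coordinates are disjoint. It is therefore unaltered by moving just one other coordinate, as we see by comparing the tuples before and after the move with a third which is slightly larger than both in every coordinate other than $i$.

Such single moves connect all choices of the other coordinates compatible with $\rho$ and $\rho'$. So the change is a function $\Delta_i(\rho,\rho')$ alone, and it equals $e_i(\rho)+e_i(\rho')$ where $e_i(\rho):=\Delta_i(\rho,0)$. The class $g'(q)+\sum_ie_i(q_i)$ is then unchanged by moving any one coordinate. It is therefore constant, and the constant may be absorbed into $e_1$.
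\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.nc}]
By Lemma \ref{lem.word} there is a word of greatest length, say $j$. Order the finite set $\Sigma$ of its letters. Among the words of terms which lie in $\Sigma^j$ let $\omega$ be the lexicographically greatest, and let $g:G^m\to G$ be a term with this word. Let $\Omega$ be the lexicographically greatest interleaving of two copies of $\omega$. Choose a partition $P,Q$ of $\{1,\dots,2m\}$ so that the letters of $g(q_P)$ and $g(q_Q)$, read in order of position, spell $\Omega$.

Fix an increasing $q$. The pair $(g(q_P),g(q_Q))$ is generic. Let $w$ be its sum, and write $\mu:=\nu*\nu(w)$ and $\pi_k:=\pi_k(w)$. We shall show that there is almost no cancellation in $F*F(w)$.

Suppose that $k\le K$ and $\pi_k/\mu$ is not negligible. The pair of rank $k$ with sum $w$ has the form $(g'(q),g''(q))$ with $g',g''$ definable. It is generic by Lemma \ref{lem.gen}(1), applied to the map sending $(r,s)$ to the pair of rank $k$ with sum $r+s$. By Lemma \ref{lem.closed}, $g'$ and $g''$ are terms.

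Each of the $2j$ positions carrying a letter of $\Omega$ must carry a letter of $g'$ or of $g''$, and each of these terms has at most $j$ letters. So their words $\omega'$ and $\omega''$ are complementary subwords of $\Omega$ of length $j$. In particular $\omega',\omega''\le\omega$. If either inequality were strict, then overwriting both subwords with $\omega$ would give an interleaving of two copies of $\omega$ greater than $\Omega$. Hence $\omega'=\omega''=\omega$, and by Lemma \ref{lem.word}
\[
F(g'(q))F(g''(q))=+\pi_k^{1/p}.
\]

It remains to bound the other contributions to $F*F(w)$. By Corollary \ref{cor.few} and Markov's inequality, the set of sums for which the pairs of rank greater than $K$ carry more than a proportion $T^{-1/20}$ of the mass has negligible $\nu*\nu$-measure. Since $w$ is the sum of a generic pair, $\sum_{k>K}\pi_k\le T^{-1/20}\mu$. Thus $\pi_1\ge\mu/(2K)$, and $k=1$ is among the cases treated above. Every non-zero $\pi_k$ is at least $T^{-2D}$, so
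\[
\sum_{k>K}\pi_k^{1/p}\le T^{2D(1-1/p)}T^{-1/20}\mu\le2KT^{-1/40}\pi_1^{1/p}.
\]
If $k\le K$ and $\pi_k/\mu$ is negligible then so is $(\pi_k/\pi_1)^{1/p}$, because $p\le2$. Altogether $F*F(w)\ge\frac12\pi_1^{1/p}$, and so
\[
|F*F(w)|^p\ge\frac{\nu*\nu(w)}{8K}.
\]
The set of all $w$ satisfying this inequality is definable and contains the sum of a generic pair, so its $\nu*\nu$-measure is not negligible. Hence $\|F*F\|_p^p$ is not negligible. This contradicts $\|F*F\|_p<T^{-\eta}$.
\end{proof}

\section{Dense cosets}\label{sec.dense}

Two propositions are outstanding. For the first we quote two standard results, in which $K\ge2$. The Balog--Szemer\'edi--Gowers theorem \cite[\S2.5]{TV} says that if $B\subset G$ has at least $|B|^3/K$ solutions to $b_1+b_2=b_3+b_4$, then some $B'\subset B$ has $|B'|\ge K^{-O(1)}|B|$ and $|B'+B'|\le K^{O(1)}|B'|$. The theorem of Gowers, Green, Manners and Tao \cite{GGMT} says that if $|B'+B'|\le K|B'|$, then $B'$ is covered by at most $2K^{12}$ cosets of a subspace of size at most $|B'|$.

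\begin{proposition*}[Proposition \ref{prop.cover}]
Suppose that $S\subset G$ is non-empty with $\|1_S\|_A\le M$, and $\epsilon\in(0,\frac12]$. Then for some $K\le(M/\epsilon)^{O(1)}$ there are at most $K$ cosets, each of size between $|S|/K$ and $|S|$, which cover all but at most $\epsilon|S|$ points of $S$.
\end{proposition*}

\begin{proof}
Let $S$ have density $\alpha$, and let $B\subset S$ have density $\beta\ge\epsilon\alpha$. By Parseval's theorem and H\"older's inequality,
\[
\beta\le\|\wh{1_B}\|_4\|\wh{1_S}\|_{4/3}\le\|\wh{1_B}\|_4\|\wh{1_S}\|_1^{1/2}\|\wh{1_S}\|_2^{1/2}\le\|\wh{1_B}\|_4M^{1/2}\alpha^{1/4}.
\]
So the number of solutions to $b_1+b_2=b_3+b_4$ in $B$ is $|G|^3\|\wh{1_B}\|_4^4\ge\epsilon M^{-2}|B|^3$. The two quoted theorems give a coset $H$ with $|H|\le|S|$ and $|H\cap B|\ge|S|/K$, where $K=(M/\epsilon)^{O(1)}$. Apply this repeatedly with $B$ the part of $S$ not yet covered.
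\end{proof}

The second is a version for the spectral norm of the bound of Nisan and Szegedy \cite{NS} for block sensitivity in terms of degree.

\begin{proposition*}[Proposition \ref{prop.ind}]
Suppose that $f$ is Boolean with $\|f\|_A\le M$ and $\E f\le\frac14$; and $U_1,\dots,U_m$ are independent cosets with $\E_{U_i}f\ge\frac12$ for each $i$. Then $m=O(\log^2M)$.
\end{proposition*}

\begin{proof}
Write $U_i=x_i+W_i^\perp$, and for $t\in[0,1]$ form the Riesz product
\[
\rho_t:=\prod_{i=1}^m\big(1-t+t|W_i|1_{U_i}\big).
\]
Since the sum of the $W_i$ is direct, the Fourier coefficient of $\rho_t$ at $r_1+\dots+r_m$, where $r_i\in W_i$, is $\pm t^{|\{i:r_i\ne0\}|}$. The other coefficients vanish. In particular $\rho_t$ is non-negative with mean $1$. Hence $P(t):=\E f\rho_t=\sum_ka_kt^k$ maps $[0,1]$ into $[0,1]$, and
\[
\sum_k|a_k|\le M\quad\text{and}\quad a_1=\sum_i(\E_{U_i}f-\E f)\ge\frac m4.
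\]
The truncation of $P$ to degree $d:=\lceil\log M\rceil$ has modulus at most $2$ on $[0,\frac12]$. Markov's inequality for the derivative of a polynomial then gives $a_1\le8d^2$, as required.
\end{proof}

\begin{thebibliography}{BBCMW01}

\bibitem[ABFR94]{ABFR}
J.~Aspnes, R.~Beigel, M.~Furst, and S.~Rudich.
\newblock The expressive power of voting polynomials.
\newblock {\em Combinatorica}, 14(2):135--148, 1994.

\bibitem[BBCMW01]{BBCMW}
R.~Beals, H.~Buhrman, R.~Cleve, M.~Mosca, and R.~de~Wolf.
\newblock Quantum lower bounds by polynomials.
\newblock {\em J. ACM}, 48(4):778--797, 2001.

\bibitem[BC99]{BC}
A.~Bernasconi and B.~Codenotti.
\newblock Spectral analysis of Boolean functions as a graph eigenvalue problem.
\newblock {\em IEEE Trans. Comput.}, 48(3):345--351, 1999.

\bibitem[BGHJN26]{BGHJN}
C.~Beke, M.~K. Goh, H.~Hatami, S.~Jaffe, and D.~Naylor.
\newblock A characterization of idempotent Schur multipliers.
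\newblock 2026, arXiv:2607.14316.

\bibitem[C{\L}S13]{CLS}
E.~Croot, I.~{\L}aba, and O.~Sisask.
\newblock Arithmetic progressions in sumsets and $L^p$-almost-periodicity.
\newblock {\em Combin. Probab. Comput.}, 22(3):351--365, 2013.

\bibitem[CMS20]{CMS}
A.~Chattopadhyay, N.~S. Mande, and S.~Sherif.
\newblock The log-approximate-rank conjecture is false.
\newblock {\em J. ACM}, 67(4), 2020.

\bibitem[GGMT25]{GGMT}
W.~T. Gowers, B.~Green, F.~Manners, and T.~Tao.
\newblock On a conjecture of Marton.
\newblock {\em Ann. of Math. (2)}, 201(2):515--549, 2025.

\bibitem[Gro97]{Gro}
V.~Grolmusz.
\newblock On the power of circuits with gates of low $L_1$ norms.
\newblock {\em Theoret. Comput. Sci.}, 188(1-2):117--128, 1997.

\bibitem[GS08]{GS}
B.~Green and T.~Sanders.
\newblock Boolean functions with small spectral norm.
\newblock {\em Geom. Funct. Anal.}, 18(1):144--162, 2008.

\bibitem[Hru12]{Hru}
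E.~Hrushovski.
\newblock Stable group theory and approximate subgroups.
\newblock {\em J. Amer. Math. Soc.}, 25(1):189--243, 2012.

\bibitem[KM93]{KM}
E.~Kushilevitz and Y.~Mansour.
\newblock Learning decision trees using the Fourier spectrum.
\newblock {\em SIAM J. Comput.}, 22(6):1331--1348, 1993.

\bibitem[NS94]{NS}
N.~Nisan and M.~Szegedy.
\newblock On the degree of Boolean functions as real polynomials.
\newblock {\em Comput. Complexity}, 4(4):301--313, 1994.

\bibitem[Pou08]{Pou}
M.~Pouzet.
\newblock When is the orbit algebra of a group an integral domain? Proof of a conjecture of P.~J. Cameron.
\newblock {\em RAIRO Theor. Inform. Appl.}, 42(1):83--103, 2008.

\bibitem[San19]{San}
T.~Sanders.
\newblock Boolean functions with small spectral norm, revisited.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 167(2):335--344, 2019.

\bibitem[STV14]{STV}
A.~Shpilka, A.~Tal, and B.~L. Volk.
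\newblock On the structure of Boolean functions with small spectral norm.
\newblock In {\em Proceedings of ITCS 2014}, pages 37--48. ACM, 2014.

\bibitem[TV06]{TV}
T.~Tao and V.~H. Vu.
\newblock {\em Additive combinatorics}.
\newblock Cambridge University Press, 2006.

\bibitem[TWXZ13]{TWXZ}
H.~Y. Tsang, C.~H. Wong, N.~Xie, and S.~Zhang.
\newblock Fourier sparsity, spectral norm, and the log-rank conjecture.
\newblock In {\em Proceedings of FOCS 2013}, pages 658--667. IEEE, 2013.

\bibitem[Zha26]{Zha}
S.~Zhang.
\newblock Parity decision trees of depth $O(4^d\log\|\wh f\|_1)$ for Boolean functions $f$ of $\F_2$-degree $d$.
\newblock 2026, arXiv:2611.03452.

\end{thebibliography}

\end{document}
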